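\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}

\newenvironment{proof}{\noindent{\it Proof.~~}}{\ \rule{1mm}{2mm}\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\E}{\mathbb E}
\newcommand{\h}{\mathrm h}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}

\begin{document}
\title{On the distance from a subgroup to the normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a subgroup of a group $G$ such that $|H:H\cap H^g|\le n$ for all $g\in G$. Then $G$ has a normal subgroup $N$ with
$$|H:H\cap N|\cdot|N:H\cap N|\le n^2 .$$

This gives a polynomial bound, with the best possible exponent, in the theorem of Schlichting and of Bergman and Lenstra. By the same method, a finite group $G$ with commuting probability $\varepsilon$ has a characteristic subgroup $N$ with $|G:N|\cdot|N'|\le\varepsilon^{-1152}$. This is a polynomial form of a theorem of P.~M.~Neumann. The proofs use Hamidoune's atoms, with entropy in the place of cardinality.
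\end{abstract}

\section{Introduction}

Let $H$ be a subgroup of a group $G$, and suppose that $|H:H\cap H^g|\le n$ for every $g\in G$. Schlichting \cite{Sch} proved in 1980 that $H$ is then commensurable with a normal subgroup $N$. In 1989 Bergman and Lenstra \cite{BL} found the result independently, with $|H:H\cap N|$ and $|N:H\cap N|$ bounded in terms of $n$. Their paper contains an explicit bound, due to Neumann, which is far from polynomial. Wagner \cite{Wag} extended the theorem to other structures.

Good bounds are known for two analogues, in which a size or a dimension $r$ plays the part of $\log n$. For almost invariant subsets the bound is linear in $r$; see \cite{BPP} and \cite[Section 3]{KP}. For almost invariant subspaces, Kazhdan and Polishchuk \cite{KP} adapted the arguments of Wagner and Neumann to get $r(r+1)^{r+1}$, and conjectured a polynomial or even a linear bound. Very recently Polishchuk and Ryan \cite{PR} obtained linear bounds in modular lattices. The lattice of subgroups is not modular, and to our knowledge the original case has remained open.

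\begin{problem}\label{pb1}
Can the indices $|H:H\cap N|$ and $|N:H\cap N|$ in Schlichting's theorem be bounded by a fixed power of $n$?
\end{problem}

A related question concerns the probability $\cp(G)$ that two elements of a finite group commute. In 1989 P.~M.~Neumann \cite{PN} showed that if $\cp(G)\ge\varepsilon$, then $G$ has a normal subgroup $N$ with $|G:N|$ and $|N'|$ bounded in terms of $\varepsilon$. His argument gives $|N'|\le\exp(\varepsilon^{-O(1)})$; see \cite{Eb,To}. Conversely, $\cp(G)\ge|G:N|^{-2}|N'|^{-1}$ for every subgroup $N$.

\begin{problem}\label{pb2}
Can $|G:N|$ and $|N'|$ in Neumann's theorem be bounded by a fixed power of $1/\varepsilon$?
\end{problem}

For groups of class two and prime exponent, this amounts to comparing the slice rank and the analytic rank of a trilinear form, which was done in \cite{AKZ,CM,La}. We know of no earlier polynomial bound for general groups.

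We answer both questions in the affirmative. In Problem \ref{pb1} one may take
$$|H:H\cap N|\cdot|N:H\cap N|\le n^2$$
(Theorem \ref{main}), and for infinitely many $n$ this is sharp up to a constant factor. In Problem \ref{pb2} one may take $N$ characteristic, with
$$|G:N|\cdot|N'|\le\cp(G)^{-1152}$$
(Theorem \ref{comm}). The last exponent has not been optimized. The classification of finite simple groups is not used.

Bergman and Lenstra also proved a relative version, where $g$ ranges over a subgroup $K$ and $N$ is only required to be normalized by $K$. We show that this version admits no polynomial bound (Proposition \ref{affine}). We do not determine its true order of growth.

The method comes from Hamidoune's work on point-transitive relations \cite{H77,H06}. He minimizes the size of the boundary of a set. By submodularity, two smallest minimizers (atoms) that meet must coincide, and so the atoms inherit the symmetry of the relation. For subgroups this breaks down, since two close subgroups may generate a very large one. We therefore minimize over probability distributions, and replace union and intersection by convolution and conditioning. This device goes back to Ball's inequality for Brascamp--Lieb constants (see \cite{BCCT}, and \cite{BJ} for finite abelian groups), and it appears in entropic form as the fibring lemma of \cite{GGMT}. In those works the maps are homomorphisms. Our observation is that the inequality still holds for the coset maps $G\to G/H$, once it is averaged over the conjugates of $H$.

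\section{Terminology}

We write $H^g=g^{-1}Hg$ and $[x,y]=x^{-1}y^{-1}xy$. The derived subgroup of $H$ is $H'$, and $x^G$ is the conjugacy class of $x$. For subgroups $A,B$ and $0<t<1$, put
$$\delta(A,B)=\log|A:A\cap B|,\qquad d_t(A,B)=(1-t)\,\delta(A,B)+t\,\delta(B,A).$$
The subgroups $A$ and $B$ are {\em commensurable} if $d_t(A,B)$ is finite. If they are finite, then
\begin{equation}\label{dt}
d_t(A,B)=\delta(A,B)-t\log|A|+t\log|B|.
\end{equation}

A {\em random subgroup} $R$ of a finite group $G$ is given by a probability distribution on the subgroups of $G$. The symbol $\E$ denotes the average over $R$. We say that an automorphism {\em preserves} $R$ if it preserves this distribution, and that $R$ is {\em invariant} if all inner automorphisms preserve it.

The Shannon entropy of a random variable $X$ is $\h(X)$, and $\h(X\mid Y)$ is the conditional entropy. If $X$ takes values in $G$ and $H$ is a fixed subgroup, then $\h(XH)$ is the entropy of the random left coset $XH$.

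A {\em mean} on a set is a positive linear functional $\varphi\mapsto\int\varphi\,d\nu$ on its bounded real functions, with $\int1\,d\nu=1$. The means form a convex set, which is compact in the weak$^*$ topology.

The following three results are needed only for infinite groups.
\begin{itemize}
\item[(A)] \cite{Sch,BL} If the indices $|H:H\cap H^g|$, $g\in G$, are bounded, then $H$ is commensurable with a normal subgroup of $G$.
\item[(B)] (Dietzmann; see \cite[14.5.7]{Ro}) An element of finite order with finitely many conjugates lies in a finite normal subgroup.
\item[(C)] (B.~H.~Neumann \cite{BN}) No group is the union of finitely many cosets of subgroups of infinite index.
\end{itemize}

\section{Connectivity}

Throughout this section, $G$ is a finite group, $R$ is an invariant random subgroup of $G$, and $0<t<1$. For a random element $X$ of $G$, put
$$f_t(X)=\E\,\h(XR)-t\,\h(X).$$
Here the entropy is computed for each fixed value of $R$ and then averaged. The function $f_t$ depends continuously on the distribution of $X$, and $f_t(gX)=f_t(X)$ for all $g\in G$. Its minimum $\kappa_t$ will be called the {\em connectivity} of $R$. A distribution attaining this minimum will be called a {\em $t$-fragment}.

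We identify a subgroup $S$ with the uniform distribution on $S$. By (\ref{dt}),
\begin{equation}\label{fS}
f_t(S)=\E\,\delta(S,R)-t\log|S|=\E\,d_t(S,R)-t\,\E\log|R|.
\end{equation}

The next lemma takes the place of submodularity.

\begin{lemma}\label{submod}
Let $X$ and $Y$ be independent random elements of $G$. Let $Y_z$ denote $Y$ conditioned on the event $XY=z$. Then
$$f_t(XY)+\sum_z\mathbb P(XY=z)\,f_t(Y_z)\le f_t(X)+f_t(Y).$$
\end{lemma}

\begin{proof}
Fix a subgroup $H$. The element $XY$ determines the coset $XYH$, and therefore
$$\h(XYH)+\h(YH\mid XY)\le\h(XYH)+\h(YH\mid XYH)=\h(YH)+\h(XYH\mid YH).$$
On the event $YH=yH$, the distribution of $X$ is unchanged and $XYH=X(yHy^{-1})y$. Hence
$$\h(XYH\mid YH)=\sum_y\mathbb P(Y=y)\,\h\big(X(yHy^{-1})\big).$$
We now average over $H=R$. For each $y$, the subgroup $yRy^{-1}$ has the same distribution as $R$. We obtain
$$\E\,\h(XYR)+\E\,\h(YR\mid XY)\le\E\,\h(XR)+\E\,\h(YR).$$
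On the other hand,
$$\h(XY)+\h(Y\mid XY)=\h(X,Y)=\h(X)+\h(Y).$$
Subtracting $t$ times this identity from the last inequality gives the result.
\end{proof}

\begin{proposition}\label{atom}
Some subgroup of $G$ is a $t$-fragment, and among such subgroups there is one contained in all the others. It is mapped onto itself by every automorphism that preserves $R$. In particular it is normal.
\end{proposition}

\begin{proof}
Let $X$ and $Y$ be independent $t$-fragments. In Lemma \ref{submod} the right side is $2\kappa_t$, and each value of $f_t$ on the left is at least $\kappa_t$. So $XY$ is a $t$-fragment, and so is $Y_z$ whenever $\mathbb P(XY=z)>0$.

After a left translation, we may assume that $\mathbb P(X=1)>0$. The convolution powers of $X$ then converge to the uniform distribution on the subgroup generated by the support of $X$. All these powers are $t$-fragments. By continuity, that subgroup is a $t$-fragment.

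Suppose next that two subgroups $S$ and $T$ are $t$-fragments. Take $X$ uniform on $S$ and $Y$ uniform on $T$. Then $Y_1$ is uniform on $S\cap T$, so $S\cap T$ is a $t$-fragment. The intersection of all the subgroups that are $t$-fragments is therefore one of them. An automorphism that preserves $R$ leaves $f_t$ invariant, and hence fixes this intersection.
\end{proof}

This subgroup will be called the {\em $t$-atom} of $R$. By (\ref{fS}), the $t$-atom $N$ satisfies
\begin{equation}\label{median}
\E\,d_t(N,R)\le\E\,d_t(S,R)\qquad\mbox{for every subgroup } S \mbox{ of } G.
\end{equation}
The point is that $N$ is normal, whereas $S$ need not be. The following consequences will be used in the last section.

\begin{corollary}\label{spread}
Let $N$ be the $t$-atom of $R$ and let $Z$ be its $(1-t)$-atom.
\begin{itemize}
\item[(i)] We have $t\log|G:N|\le\E\log|G:R|$. For every subgroup $S$ of $N$,
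$$\E\log\frac{|N|}{|S(N\cap R)|}\le t\log|N:S|.$$
\item[(ii)] We have $t\log|Z|\le\E\log|R|$. For every subgroup $S$ of $G$,
$$\E\log|(S\cap R)Z:Z|\le t\log|SZ:Z|.$$
\end{itemize}
\end{corollary}

\begin{proof}
The first inequality in (i) follows from $f_t(N)\le f_t(G)$ and $\delta(N,R)\ge0$. The second one is $f_t(N)\le f_t(S)$, because
$$\delta(N,R)-\delta(S,R)=\log\frac{|N|\,|S\cap R|}{|S|\,|N\cap R|}=\log\frac{|N|}{|S(N\cap R)|}.$$

For (ii), note that $f_{1-t}(S)=t\log|S|-\E\log|S\cap R|$. Comparing $Z$ with the trivial subgroup gives the first inequality. Comparing $Z$ with $SZ$ gives
$$\E\log|SZ\cap R:Z\cap R|\le t\log|SZ:Z|.$$
Finally, $|(S\cap R)Z:Z|\le|(SZ\cap R)Z:Z|=|SZ\cap R:Z\cap R|$.
\end{proof}

\section{Conjugates}

An infinite group may have no invariant mean. To handle this, we use atoms a second time, in a lattice of normal subgroups. That lattice is modular, and this part of the argument is of the same nature as the results of \cite{PR}.

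\begin{lemma}\label{lattice}
Let $\LL$ be the set of normal subgroups of finite index in a group $M$. Let $\Phi:\LL\to[0,\infty)$ satisfy
$$\Phi(S\cap T)+\Phi(ST)\le\Phi(S)+\Phi(T),$$
and suppose that $\Phi(S)\to\infty$ as $|M:S|\to\infty$. Then $\Phi$ attains its infimum, and one of its minimizers is contained in all the others.
\end{lemma}

\begin{proof}
Let $m=\inf\Phi$. Only finitely many indices $|M:S|$ occur among the subgroups with $\Phi(S)\le m+1$. So there is a largest $k$ such that the infimum of $\Phi$ over the subgroups of index $k$ equals $m$. There is also $\eta>0$ such that $\Phi(S)\ge m+2\eta$ whenever $|M:S|>k$.

Let $S$ have index $k$, and suppose that $\Phi(S)$ and $\Phi(T)$ are both less than $m+\eta$. Then $\Phi(S\cap T)<m+2\eta$. Hence $S\cap T$ has index at most $k$, which means that $S\subset T$. It follows that only one subgroup of index $k$ satisfies $\Phi(S)<m+\eta$. This subgroup attains the value $m$ and lies in every minimizer.
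\end{proof}

\begin{theorem}\label{main}
Let $H$ be a subgroup of a group $G$ such that $|H:H\cap H^g|\le n$ for all $g\in G$, and let $0<t<1$. Then $G$ has a normal subgroup $N$ with
$$|N:H\cap N|^{1-t}\,|H:H\cap N|^{t}\le n.$$
In particular, there is a normal subgroup $N$ with $|H:H\cap N|\cdot|N:H\cap N|\le n^2$.
\end{theorem}

\begin{proof}
We have $\delta(H^g,H)=\delta(H,H^{g^{-1}})$, so $d_t(H,H^g)\le\log n$ for all $g$. We must find a normal subgroup $N$ with $d_t(N,H)\le\log n$. The last assertion is then the case $t=1/2$.

\medskip
{\bf Case 1}. $G$ is finite.

Let $R$ be a uniformly random conjugate of $H$, and let $N$ be its $t$-atom. Since $N$ is normal, (\ref{median}) gives
$$d_t(N,H)=\E\,d_t(N,R)\le\E\,d_t(H,R)\le\log n.$$

{\bf Case 2}. $G$ is infinite.

By (A), some normal subgroup $M$ is commensurable with $H$. Choose $M$ with $|H:H\cap M|$ minimal, and put $H_0=H\cap M$. Every element $\bar h\ne1$ of the finite group $HM/M$ has infinitely many conjugates in $G/M$. Otherwise (B) would give a finite normal subgroup $M_1/M$ containing $\bar h$, and $M_1$ would contradict the choice of $M$.

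Call $g\in G$ {\em good} if $H\cap H^g\subset M$. In that case $H_0\cap H^g=H\cap H^g$, and hence
\begin{equation}\label{good}
d_t(H_0,H^g)\le d_t(H,H^g)\le\log n.
\end{equation}
An element that is not good conjugates some nontrivial element of $HM/M$ into $HM/M$. So the elements that are not good lie in finitely many right cosets of subgroups of infinite index.

Let $\PP$ be the set of means on $G$ that vanish on all right cosets of subgroups of infinite index. By (C), some ultrafilter contains the complements of all these cosets, so $\PP$ is not empty. It is compact, convex and invariant under right translations.

Let $\LL$ be the set of normal subgroups of finite index in $M$. For $\nu\in\PP$ and $S\in\LL$, put
$$\Phi_\nu(S)=\int d_t(S,H^g)\,d\nu(g).$$
The integrand is bounded, since $\delta(S,H^g)\le\log|M:H_0|$ and $\delta(H^g,S)\le\log|H:H_0|+\log|M:S|$.

We check that Lemma \ref{lattice} applies to $\Phi_\nu$. Let $J$ be a conjugate of $H$. For $S\in\LL$,
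$$\delta(S,J)-\delta(J,S)=\log|M:H_0|-\log|H:H_0|-\log|M:S|.$$
Thus $d_t(S,J)$ differs by a constant from $\delta(J,S)-(1-t)\log|M:S|$. For $S,T\in\LL$ we have $|M:S\cap T|\,|M:ST|=|M:S|\,|M:T|$. Since $(J\cap S)(J\cap T)\subset J\cap ST$, we also have
$$\delta(J,S\cap T)+\delta(J,ST)\le\delta(J,S)+\delta(J,T).$$
This gives the required inequality for $\Phi_\nu$. Moreover,
$$d_t(S,J)\ge t\,\delta(J,S)\ge t\,\big(\log|M:S|-\log|M:H_0|\big),$$
so $\Phi_\nu(S)$ tends to infinity with $|M:S|$. Let $\psi(\nu)$ be the minimum of $\Phi_\nu$, and let $A_\nu$ be its smallest minimizer.

We claim that
\begin{equation}\label{psi}
\psi(\nu)\le\log n\qquad\mbox{for all }\nu\in\PP.
\end{equation}
Let $C$ be the intersection of the conjugates of $H_0$ under $M$, so that $M/C$ is finite. For a conjugate $J$ of $H$, put $\bar J=(J\cap M)C/C$. If $S$ is a subgroup with $C\subset S\subset M$, then $S\cap(J\cap M)C=(S\cap J)C$. It follows that
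$$\delta(S,J)=\delta(S/C,\bar J)+\delta(C,J),\qquad \delta(J,S)=\delta(\bar J,S/C)+\delta(J,M).$$
Hence $d_t(S,J)-d_t(S/C,\bar J)$ does not depend on $S$.

Let $T$ be a transversal of $C$ in $M$. Consider $\overline{H^{gx}}$, where $g$ is distributed according to $\nu$ and $x$ is uniform in $T$. This is an invariant random subgroup of $M/C$. Let $S/C$ be its $t$-atom, so that $S\in\LL$. By (\ref{median}) and the previous paragraph,
$$\Phi_\nu(S)=\frac1{|T|}\sum_{x\in T}\int d_t(S,H^{gx})\,d\nu(g)\le\frac1{|T|}\sum_{x\in T}\int d_t(H_0,H^{gx})\,d\nu(g).$$
For each $x$, the element $gx$ is good for all $g$ outside a set on which $\nu$ vanishes. Now (\ref{good}) gives (\ref{psi}).

The function $\psi$ is an infimum of continuous functions on $\PP$. So it is upper semicontinuous, and attains a maximum $\psi_0$. Among the means with $\psi(\nu)=\psi_0$, choose $\nu$ with $|M:A_\nu|$ minimal.

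Take $x\in G$, and let $\nu'$ be the image of $\nu$ under $g\mapsto gx$. Then $\Phi_{\nu'}(S^x)=\Phi_\nu(S)$ for all $S\in\LL$. Hence $\psi(\nu')=\psi_0$ and $A_{\nu'}=A_\nu^x$. Put $\mu=(\nu+\nu')/2$. We have
$$\psi_0\ge\psi(\mu)=\tfrac12\,\Phi_\nu(A_\mu)+\tfrac12\,\Phi_{\nu'}(A_\mu)\ge\psi_0 .$$
Thus $\psi(\mu)=\psi_0$, and $A_\mu$ minimizes both $\Phi_\nu$ and $\Phi_{\nu'}$. It therefore contains both $A_\nu$ and $A_\nu^x$. These two subgroups have the same index in $M$, and by the choice of $\nu$ the index of $A_\mu$ is no smaller. So $A_\nu=A_\mu=A_\nu^x$.

We conclude that $N=A_\nu$ is normal in $G$. By (\ref{psi}), $d_t(N,H)=\Phi_\nu(N)\le\log n$.
\end{proof}

For permutation groups the theorem reads as follows.

\begin{corollary}
Let $G$ act transitively on a set $V$, and suppose that every orbit of a point stabilizer has at most $n$ elements. Then $V$ has an invariant partition into blocks of some size $b$, such that the group induced on the set of blocks has stabilizers of some order $c$, with $bc\le n^2$.
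\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to a point stabilizer $H$, and take the orbits of $N$ as blocks. They have size $|N:H\cap N|$. The stabilizer $HN$ of a block acts on the set of blocks through $HN/N$, which has order $|H:H\cap N|$.
\end{proof}

The next example shows that the exponent $2$ cannot be lowered. It is modelled on the extremal example for almost invariant subsets.

\begin{proposition}
For infinitely many $n$, there are finite groups $H\subset G$ satisfying the hypothesis of Theorem \ref{main} such that $|H:H\cap N|\cdot|N:H\cap N|\ge n^2/60$ for every normal subgroup $N$.
\end{proposition}

\begin{proof}
Let $k\ge2$ and $\Omega=\mathbb F_2^k\setminus\{0\}$. Let $B$ be the direct product of copies of the alternating group $A_5$, indexed by $\Omega$, and put $G=B\rtimes GL_k(\mathbb F_2)$. For a nonzero linear form $\lambda$, let $H_\lambda$ be the product of the factors indexed by $\{\omega:\lambda(\omega)=1\}$. These subgroups form a conjugacy class of $G$. For $\lambda\ne\lambda'$, the index $|H_\lambda:H_\lambda\cap H_{\lambda'}|$ equals $n=60^{2^{k-2}}$.

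The subgroup $B$ is minimal normal and has trivial centralizer, so every nontrivial normal subgroup contains it. It remains to note that $|H_\lambda|=n^2$ and $|B:H_\lambda|=n^2/60$.
\end{proof}

The proof of Lemma \ref{submod} uses invariance under conjugation by the fragments themselves. Without this invariance, no polynomial bound holds.

\begin{proposition}\label{affine}
For every $m\ge2$ there are a group $G$ and subgroups $H,K$ such that $|H:H\cap H^g|\le2^m$ for all $g\in K$, while $|H:H\cap N|=m!$ for every subgroup $N$ that is commensurable with $H$ and normalized by $K$.
\end{proposition}

\begin{proof}
Let $E=\mathbb R^m/\mathbb R(1,\ldots,1)$. Let $G$ be the group of affine maps of $E$ generated by the permutations of coordinates and the translations by $\mathbb Z^m$. The stabilizer $H$ of the origin is the symmetric group of degree $m$. Let $K$ be generated by
$$\sigma(x_1,\ldots,x_m)=(x_m+1,x_1,\ldots,x_{m-1}),$$
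which has order $m$. For $0\le j<m$, the point $\sigma^j(0)$ has $j$ coordinates equal to $1$ and the others equal to $0$. Its orbit under $H$ has at most $2^m$ elements, which gives the first assertion.

Let $N$ be as in the statement. Then $NK$ is a finite group of affine maps, so it fixes a point $x\in E$. The equation $\sigma(x)=x$ in $E$ forces $x_{j-1}-x_j=1/m$ for $2\le j\le m$. Thus the coordinates of $x$ are distinct. A permutation that fixes $x$ in $E$ preserves the sum of the coordinates, so it fixes the vector $x$ itself and is trivial. Hence $H\cap N=1$.
\end{proof}

\section{Commutators}

If all conjugacy classes of $G$ have at most $n$ elements, then $G'$ is finite \cite{BN}. Its order is less than $n^{(7+\log_2n)/2}$ for $n>1$ \cite{GM}, and it can be as large as $n^{(1+\log_2n)/2}$. The bound becomes polynomial if one is allowed to pass to a subgroup.

\begin{corollary}\label{bfc}
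Suppose that every conjugacy class of a group $G$ has at most $n$ elements. Then $G$ has a normal subgroup $K$ with
$$|G:K|\cdot|[K,G]|\le n^2.$$
If $G$ is finite, one may take for $n$ the geometric mean of the numbers $|u^G|$, $u\in G$.
\end{corollary}

\begin{proof}
Let $\Delta$ be the diagonal subgroup of $G\times G$. Its conjugates are the subgroups $\Delta^{(1,u)}$ with $u\in G$. The intersection $\Delta\cap\Delta^{(1,u)}$ has index $|u^G|$ in each of the two. By Theorem \ref{main}, there is a normal subgroup $N$ of $G\times G$ with
$$|\Delta:\Delta\cap N|\cdot|N:\Delta\cap N|\le n^2.$$
If $G$ is finite, take $R=\Delta^{(1,u)}$ with $u$ uniform in $G$. Then (\ref{median}), with $t=1/2$ and $S=\Delta$, gives the same inequality with the geometric mean.

Put $K=\{k\in G:(k,k)\in N\}$. This is a normal subgroup of $G$, of index $|\Delta:\Delta\cap N|$. For $k\in K$ and $x\in G$, the subgroup $N$ contains $[(k,k),(x,1)]=([k,x],1)$. So $N$ contains $[K,G]\times1$, which meets $\Delta$ trivially. Hence $|[K,G]|\le|N:\Delta\cap N|$.
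\end{proof}

For a finite group $G$, put $a(G)=-\log\cp(G)$. We first solve Problem \ref{pb2} without asking for normality. Passing to the centralizer of a random element is the analogue of a step used for trilinear forms; compare \cite{La}.

\begin{proposition}\label{cube}
Every finite group $G$ has a subgroup $K$ with $|G:K|\cdot|K'|\le\cp(G)^{-3}$.
\end{proposition}

\begin{proof}
Let $(X,Y)$ be a uniformly random pair of commuting elements of $G$. Here $\E$ denotes the average over this pair. Given $Y=y$, the element $X$ is uniform in the centralizer $C_G(y)$. Therefore
$$2\log|G|-a(G)=\h(X,Y)\le\log|G|+\E\log|C_G(Y)|.$$
So $\E\log|G:C_G(Y)|\le a(G)$, and by symmetry $\E\log|X^G|\le a(G)$. It follows that for some $y$, the subgroup $L=C_G(y)$ satisfies
$$\log|G:L|+\frac2{|L|}\sum_{x\in L}\log|x^G|\le3a(G).$$
Now apply the second part of Corollary \ref{bfc} to $L$, noting that $|x^L|\le|x^G|$ and $K'\subset[K,L]$.
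\end{proof}

\begin{lemma}\label{halving}
Every finite group $G$ has characteristic subgroups $N$ and $Z$ such that
$$\log|G:N|+\log|Z|\le576\,a(G)\qquad\mbox{and}\qquad a\big(N/(N\cap Z)\big)\le a(G)/2.$$
\end{lemma}

\begin{proof}
Take $K$ as in Proposition \ref{cube}. Put $\alpha=\log|G:K|$ and $\beta=\log|K'|$, so that $\alpha+\beta\le3a(G)$. Let $K_1,\ldots,K_8$ be the images of $K$ under eight independent uniformly random automorphisms of $G$.

Put $t=1/48$. Let $N$ be the $t$-atom of the random subgroup $K_1\cap K_2\cap K_3\cap K_4$, and let $Z$ be the $(1-t)$-atom of the random subgroup $K_1'$. Both are characteristic, by Proposition \ref{atom}. By Corollary \ref{spread},
$$\log|G:N|+\log|Z|\le(4\alpha+\beta)/t\le576\,a(G).$$

Put $D_{11}=K_1\cap K_2$, $D_{12}=K_3\cap K_4$, $D_{21}=K_5\cap K_6$ and $D_{22}=K_7\cap K_8$. For $i,j\in\{1,2\}$, set
$$P_i=N\cap D_{i1}\cap D_{i2},\qquad Q_j=N\cap D_{1j}\cap D_{2j},\qquad s_{ij}=|D_{ij}'Z:Z|.$$
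The subgroups $P_1$ and $P_2$ are independent, and $\log|N:P_1|\le4\alpha$. The same holds for $Q_1$ and $Q_2$. We condition on $P_1$, respectively $Q_1$, and apply Corollary \ref{spread}(i). This gives
\begin{equation}\label{PQ}
\E\log\frac{|N|}{|P_1P_2|}\le4t\alpha,\qquad\E\log\frac{|N|}{|Q_1Q_2|}\le4t\alpha.
\end{equation}
We have $D_{11}'\subset K_1'\cap K_2'$, and similarly for the other $D_{ij}$. So Corollary \ref{spread}(ii) gives
\begin{equation}\label{sij}
\E\log s_{ij}\le t\beta.
\end{equation}

Fix the eight subgroups, and let $y=y_1y_2$ with $y_j\in Q_j$. Both $P_i$ and $Q_j$ lie in $D_{ij}$. Hence, modulo $Z$, the element $y_j$ has at most $s_{ij}$ conjugates under $P_i$. Let $C_i$ be the subgroup of those elements of $P_i$ that commute with both $y_1$ and $y_2$ modulo $Z$. Then $|P_i:C_i|\le s_{i1}s_{i2}$, and so
$$|C_1C_2|=\frac{|C_1|\,|C_2|}{|C_1\cap C_2|}\ge\frac{|P_1P_2|}{s_{11}s_{12}s_{21}s_{22}}.$$
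Every element of $C_1C_2$ commutes with $y$ modulo $Z$. Summing over $y\in Q_1Q_2$, we get
$$\cp\big(N/(N\cap Z)\big)\ge\frac{|P_1P_2|}{|N|}\cdot\frac{|Q_1Q_2|}{|N|}\cdot\frac1{s_{11}s_{12}s_{21}s_{22}}.$$
Take logarithms and average. By (\ref{PQ}) and (\ref{sij}),
$$a\big(N/(N\cap Z)\big)\le8t\alpha+4t\beta\le24t\,a(G)=a(G)/2,$$
as required.
\end{proof}

\begin{theorem}\label{comm}
Every finite group $G$ has a characteristic subgroup $N$ with
$$|G:N|\cdot|N'|\le\cp(G)^{-1152}.$$
\end{theorem}

\begin{proof}
We use induction on $|G|$. If $G$ is abelian, take $N=G$. Otherwise $a(G)>0$. Let $N_0$ and $Z$ be given by Lemma \ref{halving}, and put $F=N_0/(N_0\cap Z)$. Since $a(F)<a(G)$, we have $|F|<|G|$. So $F$ has a characteristic subgroup $F_1$ with
$$\log|F:F_1|+\log|F_1'|\le1152\,a(F)\le576\,a(G).$$
The preimage $N$ of $F_1$ in $N_0$ is characteristic in $G$. We have $|G:N|=|G:N_0|\,|F:F_1|$ and $|N'|\le|Z|\,|F_1'|$. Hence $\log|G:N|+\log|N'|\le1152\,a(G)$.
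\end{proof}

Together with the lower bound for $\cp(G)$ recalled in the introduction, this shows that for every finite group, $1/\cp(G)$ and the least value of $|G:N|\cdot|N'|$ over the normal subgroups $N$ are each bounded by a fixed power of the other.

\end{document}
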